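\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frR}{\mathfrak{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\SF}{\mathsf{SF}}
\newcommand{\tG}{\widetilde{G}}
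\newcommand{\bD}{\bar{\Delta}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SYM}{SYM}

\begin{document}

\title[Classification of Vertex Algebras with $\calN=4$ Symmetry]{Reflection Groups and the Classification of Vertex Algebras with $\calN=4$ Symmetry and Symplectic Higgs Branch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonetti, Meneghelli and Rastelli conjectured that every vertex operator superalgebra coming from a four-dimensional $\calN\ge3$ superconformal field theory is a finite orbifold of an algebra $\W_{\Gamma_0}$ attached to a crystallographic reflection group $\Gamma_0$. Apart from the crystallographic condition, we prove this for all simple $\calN=2$ vertex operator superalgebras with an $R$-filtration whose Higgs branch is a variety with symplectic singularities, under a mild finiteness assumption. We also show that $\W_{\Gamma_0}$ is unique and that its central charge obeys the Shapere-Tachikawa formula.

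For small $\calN=4$ symmetry the classification is complete: these algebras correspond bijectively to finite orthogonal groups with a normal reflection subgroup. In physical terms, the only such $\calN=4$ chiral algebras are finite orbifolds of products of free fields, Yang-Mills algebras and their analogues of types $H_3$, $H_4$ and $I_2(n)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\frh=\C^r$, and let $\Gamma\subset\GL(\frh)$ be a finite group. The quotient
\[
\calM_\Gamma=(\frh\oplus\frh^*)/\Gamma
\]
has symplectic singularities \cite{Bea00}. For a reflection group $\Gamma_0$ with degrees $p_1,\dots,p_r$, Bonetti, Meneghelli and Rastelli \cite{BMR19} predicted a simple $\calN=2$ vertex operator superalgebra $\W_{\Gamma_0}$ that quantises $\calM_{\Gamma_0}$, has the chiral ring $\C[\frh]^{\Gamma_0}$ and has the central charge
\begin{equation}\label{eq:ST}
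c_{\Gamma_0}=-3\sum_{i=1}^r(2p_i-1)
\end{equation}
given by the Shapere-Tachikawa formula \cite{ST08}. For real $\Gamma_0$ it should have small $\calN=4$ symmetry.

The motivation is the 4D/2D duality $\mathcal{T}\mapsto\mathbb{V}(\mathcal{T})$ of \cite{BLL15}. It sends a four-dimensional superconformal field theory with $\calN=3$ or $\calN=4$ supersymmetry to a vertex operator superalgebra with $\calN=2$ or small $\calN=4$ symmetry, respectively. It is an old question whether the Yang-Mills theories $\SYM_\frg$ are essentially the only $\calN=4$ theories. The introduction of \cite{BMR19} singles out the vertex algebra version of this question, and of its $\calN=3$ analogue, as perhaps the most interesting open problem. The conjectured answer is that only the $\W_{\Gamma_0}$ with $\Gamma_0$ crystallographic and their finite orbifolds occur.

Work so far has concerned particular algebras. Rank one was studied in \cite{Ada16,NT16}. Arakawa, Kuwabara and M\"oller \cite{AKM23} constructed quasi-lisse algebras for all symmetric groups from Hilbert schemes of points. A universal algebra for type $A$ was investigated by bootstrap methods in \cite{BM25,GL25}, starting from a prescribed list of generators, and He \cite{He26} determined strong generators of $\mathbb{V}(\SYM_{\mathfrak{sl}_N})$. In each case the group is part of the input.

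\medskip

In this article we address the classification problem, where no group, generators or free fields are given. Some input from four dimensions is needed, and we use two pieces. First, $\mathbb{V}(\mathcal{T})$ carries an $R$-filtration, from which one reads off the Higgs chiral ring $H$ \cite{BR18,ABLR25}. Second, $H$ is expected to be the coordinate ring of a variety with symplectic singularities. We say that a simple algebra with these properties and one finiteness condition is \emph{of Higgs type}; see Definition~\ref{def:higgs}.

Let $\calF$ be the tensor product of $r$ copies of the $\beta\gamma$-system, with generators $x,y$, and of the symplectic fermions $\SF$, with generators $\chi,\psi$, in which all non-zero polynomials in $x$ are inverted. For a finite real reflection group $\Gamma_0\subset O(r)$, possibly trivial, let $\delta(x)$ be the product of the positive roots and $u=\nabla\log\delta$. Let $\W_{\Gamma_0}\subset\calF$ be generated by $\C[x]^{\Gamma_0}$ and
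\begin{equation}\label{eq:N4}
\begin{aligned}
G^+&=x\cdot\chi,&\qquad G^-&=y\cdot\chi-\partial(u\cdot\chi),\\
\tG^+&=x\cdot\psi,&\tG^-&=y\cdot\psi-\partial(u\cdot\psi).
\end{aligned}
\end{equation}

\begin{maintheorem*}
Consider pairs $(\Gamma_0,\Gamma)$, where $\Gamma\subset O(r)$ is a finite group, $r\ge0$, and $\Gamma_0\subset\Gamma$ is a normal subgroup generated by reflections. The assignment
\[
(\Gamma_0,\Gamma)\longmapsto\W_{\Gamma_0}^{\Gamma}
\]
is a bijection from the conjugacy classes of such pairs to the isomorphism classes of small $\calN=4$ vertex operator superalgebras of Higgs type. The algebra $\W_{\Gamma_0}^{\Gamma}$ has central charge $c_{\Gamma_0}$ and normalised Higgs branch $\calM_\Gamma$.
\end{maintheorem*}

The algebra $\W_{\Gamma_0}$ is the tensor product of the algebras of the irreducible factors of $\Gamma_0$ and of copies of $\beta\gamma\otimes\SF$. For the Weyl group of $\frg$ it is $\mathbb{V}(\SYM_\frg)$ (Corollary~\ref{cor:SYM}). Thus the only other building blocks are those of the non-crystallographic Coxeter groups.

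Most of the proof uses only $\calN=2$ symmetry, and gives the following result (see Theorem~\ref{thm:N2}).

\begin{theorem*}
Let $V$ be an $\calN=2$ vertex operator superalgebra of Higgs type. Then $V$ determines a finite group $\Gamma\subset\GL(\frh)$ and a normal complex reflection subgroup $\Gamma_0$, and is determined by them. It has normalised Higgs branch $\calM_\Gamma$, chiral ring $\C[\frh]^\Gamma$ and central charge $c_{\Gamma_0}$. Moreover, there is an algebra $\W_{\Gamma_0}$ of Higgs type belonging to the pair $(\Gamma_0,\Gamma_0)$, and $V\cong\W_{\Gamma_0}^\Gamma$.
\end{theorem*}

The results have three limits. The crystallographic condition does not follow from our hypotheses, as the Main Theorem shows; in physics it comes from the electromagnetic charge lattice \cite{CC18}. We do not decide which non-real reflection groups occur. Finally, we neither assume nor prove strong finite generation, and we do not compute associated varieties.

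\medskip

Physical arguments for the flatness of $\calN\ge3$ moduli spaces are well known \cite{ABM19}. Our proof expands the supercurrents in flat sections of a bundle on the Higgs branch and uses Braun's theorem \cite{Bra21} on fundamental groups of klt singularities. The idea of finding free fields at a generic point of the Higgs branch is taken from \cite{BMR19,BeMR19}, and the correction term in \eqref{eq:N4} has the form of the coordinate anomaly of the chiral de Rham complex \cite{MSV99}. Simplicity rests on an argument of Levasseur and Stafford \cite{LS95}.

\subsection*{Outline}
Section~\ref{sec:setup} contains the definitions and a localisation procedure. In Section~\ref{sec:flat} we show that the Higgs branch is a finite quotient of a vector space, and in Section~\ref{sec:free} we embed $V$ into $\calF$. In Section~\ref{sec:full} we characterise the subalgebras of $\calF$ that arise and find the reflection group. Section~\ref{sec:unique} proves uniqueness and the orbifold description by reduction to rank one. Section~\ref{sec:N4} completes the proof of the Main Theorem, and Section~\ref{sec:SYM} treats Yang-Mills theory.

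\subsection*{Notation}
We work over $\C$ and write $a(z)=\sum_na_{(n)}z^{-n-1}$. Brackets of operators are supercommutators. A vertex operator superalgebra is of CFT-type: its weights lie in $\frac12\Z_{\ge0}$, its weight spaces are finite-dimensional and $V_0=\C\one$. We use linear coordinates $x^1,\dots,x^r$ on $\frh$ and dual coordinates $y_1,\dots,y_r$ on $\frh^*$, with $\{y_i,x^j\}=\delta_i^j$. We put $K=\C(x)$ and $\partial_i=\partial/\partial x^i$. For a prime divisor $Z\subset\frh$, let $\calO_Z\subset K$ be its local ring and $\Gamma_Z\subset\Gamma$ its pointwise stabiliser. This group is cyclic, and it is trivial unless $Z$ is the mirror of a reflection.

\section{Vertex Superalgebras of Higgs Type}\label{sec:setup}

In this section, we define the algebras to be classified and the free fields in which they will be realised.

\subsection{Superconformal Structures}

An $\calN=2$ vertex operator superalgebra $V$ has an even element $J$ and odd elements $Q,G$ that, with the conformal vector $T$, satisfy the relations of the $\calN=2$ superconformal algebra. We normalise them by $Q(z)Q(w)\sim G(z)G(w)\sim0$ and
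\begin{equation}\label{eq:QG}
Q(z)G(w)\sim\frac{c/3}{(z-w)^3}+\frac{J(w)}{(z-w)^2}+\frac{L(w)}{z-w},\qquad L=T+\tfrac12\partial J.
\end{equation}
We require $J_{(0)}$ to be semisimple with integer eigenvalues. Let $V_{h,m}$ be the subspace where $T_{(1)}=h$ and $J_{(0)}=2m$. Elements of $V_{h,m}$ of pure parity are called homogeneous. We put
\[
\Delta=h-m,\qquad\bD=h+m,
\]
call $\Delta$ the \emph{degree} and write $V^{[\Delta]}$ for the part of degree $\Delta$. Then $(\Delta,\bD)$ equals $(1,2)$ for $Q$ and $(2,1)$ for $G$, and
\begin{equation}\label{eq:modes}
[Q_{(0)},G_{(1)}]=\Delta,\qquad[Q_{(1)},G_{(0)}]=\bD,\qquad[Q_{(1)},G_{(1)}]=T_{(2)}.
\end{equation}
Passing from $(J,Q,G)$ to the opposite structure $(-J,G,Q)$ exchanges $\Delta$ and $\bD$.

For the small $\calN=4$ algebra we use the generators $J^0,J^\pm,G^\pm,\tG^\pm,T$ of \cite{AKM23}. They satisfy $G^a(z)G^b(w)\sim\tG^a(z)\tG^b(w)\sim0$ and
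\begin{equation}\label{eq:GG}
G^a(z)\tG^b(w)\sim\frac{\epsilon^{ab}c/3}{(z-w)^3}+\frac{2J^{ab}(w)}{(z-w)^2}+\frac{\epsilon^{ab}T(w)+\partial J^{ab}(w)}{z-w},
\end{equation}
with $\epsilon$ antisymmetric, $\epsilon^{+-}=1$, $J^{\pm\pm}=J^\pm$ and $J^{\pm\mp}=J^0/2$. The underlying $\calN=2$ structure is $(J^0,G^+,\tG^-)$. Isomorphisms are required to preserve the superconformal generators.

\subsection{$R$-Filtrations and the Higgs Branch}

\begin{definition}
An \emph{$R$-filtration} on $V$ is an increasing filtration $(\frR_p)_{p\in\frac12\Z}$ by subspaces spanned by homogeneous elements such that:
\begin{enumerate}[label=(R\arabic*)]
\item $\partial\frR_p\subset\frR_p$, and $(\frR_p)_{(n)}\frR_q$ lies in $\frR_{p+q}$ for $n<0$ and in $\frR_{p+q-1}$ for $n\ge0$;
\item $V_{h,m}\subset\frR_h$, $V_{h,m}=0$ for $h<|m|$, and $V_{h,\pm h}\cap\frR_p=0$ for $p<h$;
\item $Q,G\in\frR_1$.
\end{enumerate}
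\end{definition}

In physical terms, (R2) says that $R\le h$ and that the operators saturating the bound $h\ge|m|$ are Higgs branch operators. We shall not use any positivity.

It is convenient to use the decreasing filtration $F^s=\bigoplus_h(V_h\cap\frR_{h-s})$. It satisfies
\begin{equation}\label{eq:F}
\begin{gathered}
F^0=V,\qquad\partial F^s\subset F^{s+1},\qquad(F^s)_{(-1)}F^t\subset F^{s+t},\\
(F^s)_{(n)}F^t\subset F^{s+t-n}\quad(n\ge0).
\end{gathered}
\end{equation}
Hence $\gr V=\bigoplus_sF^s/F^{s+1/2}$ is a vertex Poisson superalgebra. Its lowest piece $H=\gr^0V$ is a Poisson superalgebra, the \emph{Higgs chiral ring}, and $\Spec H$ is the \emph{Higgs branch}. The next piece $M=\gr^{1/2}V$ is a Poisson module over $H$. As $\gr V$ has no negative pieces, $\langle a,b\rangle=a_{(1)}b$ is an $H$-bilinear pairing $M\times M\to H$. It is invariant under the operators $\{f,\cdot\}=f_{(0)}$, $f\in H$.

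\begin{definition}\label{def:higgs}
$V$ is \emph{of Higgs type} if it is simple and admits an $R$-filtration such that:
\begin{enumerate}[label=(H\arabic*)]
\item $H$ is a purely even, finitely generated domain, and the normalisation of $\Spec H$ has symplectic singularities, with a symplectic form inducing the bracket of $H$;
\item $M$ is a finitely generated $H$-module.
\end{enumerate}
\end{definition}

Condition (H2) is automatic if $V$ is strongly finitely generated, because $M$ is a quotient of an ideal of Zhu's $C_2$-algebra. The filtration is not part of the data that we classify. By (R2), the \emph{chiral ring} $A=V^{[0]}$ and the \emph{antichiral ring} $\bar A=\ker\bD$ are identified with the parts of $H$ where $\Delta=0$ and $\bD=0$, respectively.

\subsection{\'Etale Localisation}

The following construction is in the spirit of \cite{MSV99,KV04}. In it, ``graded'' means graded by a degree $\Delta\in\frac12\Z_{\ge0}$ that behaves like a conformal weight, with purely even part of degree zero.

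\begin{lemma}\label{lem:loc}
Let $V$ be a graded vertex superalgebra, $A=V^{[0]}$ and $B$ a localisation of an \'etale $A$-algebra.
\begin{enumerate}
\item There is a graded vertex superalgebra $V_B$ with $V_B^{[0]}=B$ and a morphism $V\to V_B$. It is spanned by the $g_{(-1)}v$ with $g\in B$, $v\in V$. A morphism $V\to V'$ and a compatible map $B\to V'^{[0]}$ extend uniquely to $V_B\to V'$.
\item Graded ideals $N\subset V$ localise to ideals $N_B\subset V_B$ with $N_B^{[0]}=B\otimes_AN^{[0]}$. A filtration as in \eqref{eq:F} extends to $V_B$, with $\gr V_B=B\otimes_A\gr V$.
\item Let $A$ be a domain and $B/\Frac A$ a finite Galois extension with group $\Gamma$. Then $V_B^\Gamma$ is obtained from $V$ by inverting the operators $f_{(-1)}$, $0\ne f\in A$. If $V$ is simple, then $V\subset V_B$, and if in addition $A\cap F^{1/2}=0$, then $\bigcap_sF^sV_B=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
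The modes of elements of $A$ commute, so $S=\Sym(A)$ acts on $V$ by $f\mapsto f_{(-1)}$. Let $I$ be the kernel of $S\to A$. Each term of $(fg)_{(-1)}-f_{(-1)}g_{(-1)}$ contains a mode that lowers the degree. Thus $I^kV^{[\Delta]}=0$ for $k>\Delta$. By the invariance of \'etale maps under nilpotent thickenings, $B$ lifts uniquely to a localised \'etale algebra $S_B$ over $S/I^k$. Put $V_B^{[\Delta]}=S_B\otimes_SV^{[\Delta]}$, which is independent of $k$.

We have
\[
[a_{(n)},f_{(-1)}]=\sum_{j\ge0}\tbinom nj(a_{(j)}f)_{(n-1-j)},
\]
and $a_{(j)}f$ has degree at most $\Delta(a)-1$. So $a_{(n)}$ is a differential operator of $S$-modules of order at most $\Delta(a)$. Likewise $\partial$ has order at most one. By skew-symmetry, each product $V^{[\Delta]}\times V^{[\Delta']}\to V^{[\Delta'']}$ is a bidifferential operator. Polydifferential operators extend uniquely and functorially along \'etale base change. Hence the products extend to $V_B$, as do the axioms, which are identities between such operators.

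On $I^jV_B/I^{j+1}V_B$ the operator $g_{(-1)}$ is multiplication by $g\in B$, again by uniqueness. This gives the spanning statement. The lifting property of $S_B$ gives the map to $V'$. Part (2) follows from flatness, since $I$ annihilates $\gr V$. The first claim of (3) is Galois descent. Finally, $\bigcap_sF^sV_B$ is a $\Gamma$-stable $S_B$-submodule and an ideal not containing $\one$. By descent it is generated by its intersection with $V$, which is zero.
\end{proof}

\subsection{Free Fields}

Let $\calF_0=(\beta\gamma\otimes\SF)^{\otimes r}$, with even generators $x^i,y_i$, odd generators $\psi^i,\chi_i$ and
\[
y_i(z)x^j(w)\sim\frac{\delta_i^j}{z-w},\qquad\chi_i(z)\psi^j(w)\sim\frac{\delta_i^j}{(z-w)^2}.
\]
Give $x$ degree $0$ and $y,\psi,\chi$ degree $1$, and put $\calF=(\calF_0)_K$. As a vector space,
\[
\calF=K\otimes\C[x^i_{(-n-1)},y_{i(-n)}\mid n\ge1]\otimes\Lambda(\psi^i_{(-n)},\chi_{i(-n)}\mid n\ge1),
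\]
where the \emph{coefficients} in $K$ are functions of the $x^i_{(-1)}$. The algebra $\calF$ is simple because $\calF_0$ is. The group $\GL(\frh)$ acts on it, with $\psi$ transforming like $x$ and $\chi$ like $y$.

Filter $\calF$ as in \eqref{eq:F} by giving $K$ and $y$ the value $s=0$ and $\psi,\chi$ the value $s=1/2$, each derivative adding $1$. The leading term $\sigma(v)\in\gr\calF$ of $v\ne0$ is its \emph{symbol}. The class of $v$ in $\gr^0\calF=K[y]$ is its \emph{Higgs symbol}.

\begin{lemma}\label{lem:N2}
Let $u=\sum u_i\,dx^i$ be a closed rational one-form such that $\kappa=\sum x^iu_i$ is constant. Then
\begin{equation}\label{eq:free}
\begin{aligned}
Q&=\textstyle\sum x^i\chi_i,&\quad J&=\textstyle\sum(x^iy_i-u_i\partial x^i),\\
G&=\textstyle\sum(y_i\psi^i-\partial(u_i\psi^i)),&L&=\textstyle\sum(y_i\partial x^i-\chi_i\psi^i-\partial(u_i\partial x^i))
\end{aligned}
\end{equation}
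satisfy the $\calN=2$ relations with $c=-3(r+2\kappa)$. The weights $(h,m)$ are $(\frac12,\frac12)$ for $x$, $(\frac12,-\frac12)$ for $y$ and $(1,0)$ for $\psi,\chi$.
\end{lemma}

\begin{proof}
Wick's formula gives \eqref{eq:QG} and $Q(z)Q(w)\sim0$. Since $du=0$, it also gives $G(z)G(w)\sim0$ and $(\sum u_i\partial x^i)_{(0)}=0$. The latter yields the weights. For $n\ge1$ we have $Q_{(n)}J=Q_{(n)}Q_{(1)}G=0$, and similarly $G_{(n)}J=0$. As $J$ and $L$ are products of $Q$ and $G$, the commutator formula determines the remaining relations.
\end{proof}

\section{Flatness of the Higgs Branch}\label{sec:flat}

In this section and the next, $V$ is of Higgs type with a chosen $R$-filtration. We show that the supercurrents provide linear coordinates on a finite cover of the Higgs branch. Let $H^\nu$ be the normalisation of $H$ and $X=\Spec H^\nu$.

\begin{lemma}\label{lem:codim}
Let $X^\circ\subset X_{\mathrm{reg}}$ be the open set where the $df$, $f\in H$, span the cotangent space. Its complement in $X$ has codimension at least two.
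\end{lemma}

\begin{proof}
Suppose that the complement has a divisorial component $D$, with equation $t=0$ near a general point. The Hamiltonian fields of elements $f\in H$ preserve the subsheaf $\calO\,dH\subset\Omega^1$, so they are tangent to $D$. Thus $\{t,f\}=0$ on $D$. Then $\{t,\cdot\}$ is a non-zero vector field on $D$ that kills the image of $H$. This is impossible, since $\C(D)$ is algebraic over that image.
\end{proof}

\begin{proposition}\label{prop:flat}
There are $r\ge0$, a finite group $\Gamma\subset\GL(\frh)$ and an isomorphism of Poisson algebras $H^\nu\cong\C[x,y]^\Gamma$ under which $\Delta$ and $\bD$ are the degrees in $y$ and in $x$, respectively.
\end{proposition}

\begin{proof}
Symplectic singularities are klt \cite{Bea00}. By \cite{Bra21}, the smooth locus of a small neighbourhood of a klt point has finite fundamental group. Since $X$ is a cone, $\Gamma=\pi_1(X^\circ)=\pi_1(X_{\mathrm{reg}})$ is finite. The universal cover $Y^\circ\to X^\circ$ extends to a finite map $Y\to X=Y/\Gamma$, where $Y$ is normal and affine and $Y\setminus Y^\circ$ has codimension at least two. So $\C[Y]$ is a Poisson algebra.

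A finite cover of the torus defined by $(h,m)$ acts on $Y$. Thus $\C[Y]$ is graded by $(h,m)\in\mathbb{Q}^2$. As it is a domain integral over $H$, its weights satisfy
\begin{equation}\label{eq:BPS}
h\ge|m|,
\end{equation}
and only constants have $h=0$.

The bracket of $H$ is generically non-degenerate. Hence $\Frac(H)\otimes_HM$ has a flat connection whose derivative along the Hamiltonian field of $f$ is $\{f,\cdot\}$. The $\calO_{X^\circ}$-span of the odd part of $M$ is coherent by (H2), and stable under the connection by the choice of $X^\circ$. It is therefore a flat bundle, and $\langle\cdot,\cdot\rangle$ is a flat pairing on it. On $Y^\circ$ choose a basis of flat holomorphic sections $e_\alpha$ that are eigenvectors of the torus. They have $m=0$, since $2m=\{J,\cdot\}$. Write
\begin{equation}\label{eq:expand}
Q=\sum q_\alpha e_\alpha,\qquad G=\sum g_\alpha e_\alpha.
\end{equation}
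The holomorphic functions $q_\alpha,g_\alpha$ extend to $Y$ and are homogeneous, so they lie in $\C[Y]$. They have $m=\frac12$ and $m=-\frac12$, respectively. Hence they have $h\ge\frac12$ by \eqref{eq:BPS}.

For $f\in H$, the relations \eqref{eq:modes} give $\Delta f=\langle G,Q_{(0)}f\rangle$ and $\bD f=\langle Q,G_{(0)}f\rangle$ in $\gr V$. Adding them, we obtain for $f$ of weight $h$
\[
2hf=\sum_{\alpha,\beta}\langle e_\alpha,e_\beta\rangle\bigl(g_\alpha\{q_\beta,f\}+q_\alpha\{g_\beta,f\}\bigr).
\]
This is an identity of derivations, so it holds on $\C[Y]$. The $\langle e_\alpha,e_\beta\rangle$ are constants and the bracket has weight $-1$. Comparing weights, we may keep only the terms in which both coefficient functions have $h=\frac12$.

By induction on $h$, the algebra $\C[Y]$ is generated by its subspaces $E_\pm$ of weights $(\frac12,\pm\frac12)$. These are isotropic for the bracket. They are dual to each other, since Poisson central functions are constant. The Poisson algebra $\Sym(E_+\oplus E_-)$ is simple, so it equals $\C[Y]$. Take for $x$ and $y$ dual bases of $E_+$ and $E_-$.
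\end{proof}

In particular, $\C[x]$ is finite over $A$ and $\C[y]$ is finite over $\bar A$.

\begin{lemma}\label{lem:classical}
We have $\Frac A=K^\Gamma$ and $K\otimes_AH=K[y]$. In $K\otimes_AM$,
\[
Q=\sum x^i\chi_i,\qquad G=\sum y_i\psi^i
\]
with odd elements $\chi_i,\psi^i$ of degree one that Poisson commute with $K[y]$.
\end{lemma}

\begin{proof}
The conductor of $H\subset H^\nu$ is a non-zero graded Poisson ideal of $H$. A non-zero element of minimal degree in it commutes with $A$, hence with all $x^i$, and so lies in $A$. Thus $H$ and $H^\nu$ agree after inverting an element of $A$. This proves the first two claims.

The $K[y]$-module $K\otimes_AM$ is finitely generated and has a connection, so it is torsion-free. By \eqref{eq:expand}, all sufficiently high covariant derivatives of $G$ in $x$ and $y$ vanish. Taylor's formula gives $G=\sum x^ay^be_{ab}$ with flat $e_{ab}\in K\otimes_AM$, where $|b|=|a|+1$ and $\Delta(e_{ab})=2-|b|$. By (R2), $M$ lives in positive degrees. Hence $|b|=1$ and $a=0$. For $Q$ the conditions are $|a|=|b|+1$ and $1-|b|>0$.
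\end{proof}

\section{Free-Field Realisation}\label{sec:free}

We now lift Lemma~\ref{lem:classical} from $\gr V$ to the localisation $V_K$.

\begin{theorem}\label{thm:free}
There is a $\Gamma$-equivariant filtered isomorphism $V_K\cong\calF$ under which the $\calN=2$ structure becomes \eqref{eq:free} for a $\Gamma$-invariant form $u$. In particular, $V\subset\calF^\Gamma$. Up to a linear change of coordinates, $\Gamma$ and $u$ depend only on $V$ and its $\calN=2$ structure.
\end{theorem}

\begin{proof}
\emph{Generators.} The operator $Q_{(0)}$ is odd and preserves the degree, so it kills $K$. By Lemma~\ref{lem:classical}, in $\gr V_K$ we have $G_{(0)}x^i=\psi^i$ and $Q_{(0)}y_i=-\chi_i$. Hence $Q_{(0)}\psi^i=\partial x^i$ and
\[
L=Q_{(0)}G=\sum(y_i\partial x^i-\chi_i\psi^i)\in\gr^1V_K.
\]
By the Leibniz rule, $\Delta v=L_{(1)}v$ lies in the differential ideal generated by $\partial x,y,\psi,\chi$, for every $v\in\gr V_K$. By induction on the degree, these elements and their derivatives generate $\gr V_K$ over $K$. So $\gr^sV_K^{[\Delta]}=0$ for $s>\Delta$. By Lemma~\ref{lem:loc}~(3), the filtration on each $V_K^{[\Delta]}$ is then finite. Thus $K$ and $V_K^{[1]}$ generate $V_K$.

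\emph{Fermions.} The odd part of $V_K^{[1]}$ is concentrated in $s=\frac12$, so $\psi^i$ and $\chi_i$ lift uniquely. In $V_K$ we have $Q=\sum x^i\chi_i$, $\psi^i=G_{(0)}x^i$ and $\chi_i=-Q_{(0)}v_i$, where $v_i\in V_K^{[1]}$ is any even lift of $y_i$. Let $\calD$ be the subalgebra generated by $K$ and the even part of $V_K^{[1]}$, and let $\theta,\theta'$ be among the $\psi^i,\chi_i$. For $v\in\calD^{[1]}$, the class of $v_{(0)}\theta$ in $\gr^{1/2}$ vanishes by Lemma~\ref{lem:classical}. Hence $v_{(0)}\theta=0$. Also $v_{(1)}\theta=0$ and $K_{(0)}\theta=0$ by parity. So $\theta$ commutes with $\calD$.

An element of $\calD^{[1]}$ commuting with $K$ has the form $\sum f_j\partial x^j$, and $v_{i(1)}$ sends it to $f_i$. Since $\theta_{(0)}\theta'\in\calD^{[1]}$ commutes with all of $\calD$, it is zero. Next,
\[
\chi_{i(1)}\theta=-[Q_{(0)},v_{i(1)}]\theta=v_{i(1)}Q_{(0)}\theta
\]
gives $\chi_{i(1)}\psi^j=\delta_i^j$ and $\chi_{i(1)}\chi_j=0$. Finally, $G_{(n)}\psi^j=-G_{(0)}G_{(n)}x^j=0$ for $n\ge0$. Thus $\psi^j$ commutes with $G$ and $x^i$, and so with $\psi^i$. The $\psi^i,\chi_i$ are therefore symplectic fermions. As these form a simple algebra, $V_K=\calD\otimes\SF^{\otimes r}$.

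\emph{Bosons.} The element $G$ is odd of degree two and commutes with the $\psi^j$. So it has a unique expression
\[
G=\sum(y_i\psi^i-\partial(u_i\psi^i)),\qquad y_i\in\calD^{[1]},\ u_i\in K.
\]
From $G_{(0)}x^j=\psi^j$ we get $y_{i(0)}x^j=\delta_i^j$. We have $G_{(0)}\chi_j=-\partial y_j$, so $G_{(0)}^2=0$ shows that $\partial$ kills
\[
G_{(0)}y_j=\sum_i\bigl((y_{i(0)}y_j)\psi^i+(y_{i(1)}y_j)\partial\psi^i\bigr).
\]
Taking the coefficients of $\partial^2\psi^i$ and then of $\partial\psi^i$, we see that the $y_i$ commute with each other. We obtain a filtered morphism $\calF\to V_K$. It is surjective on associated graded spaces, and injective as $\calF$ is simple. The relation $G_{(0)}G=0$ now gives $du=0$, and the third-order pole of \eqref{eq:QG} shows that $\sum x^iu_i$ is constant.

\emph{Naturality.} The elements $\psi,\chi,y,u$ were determined by $x$, $Q$ and $G$. This gives the equivariance. It remains to describe the span of the $x^i$ without the filtration. Let $K'\supset K$ be a finite extension. Then this span consists of the $f\in K'$ with $m=\frac12$ for which $G_{(0)}f=\sum\partial_if\,\psi^i$ commutes with the even part of $V_{K'}^{[1]}$. Given two filtrations, take $K'$ to contain both fields $K$.
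\end{proof}

\section{Full Subalgebras and the Reflection Group}\label{sec:full}

In this section, we characterise the image of $V$ in $\calF$ and determine $u$. We fix a form $u$ as in Lemma~\ref{lem:N2} and a finite group $\Gamma\subset\GL(\frh)$ preserving it.

\subsection{Polynomial Symbols}

Call a subalgebra $U\subset\calF$ \emph{polynomial} if it contains $Q$ and $G$, is spanned by homogeneous elements, and all its symbols have coefficients in $\C[x]$. The weights in Lemma~\ref{lem:N2} show that $U$ is then of CFT-type and has $\Delta,\bD\ge0$. Its elements with $\bD=0$ are even and are determined by their symbols, which lie in $\C[y]$. So we may regard its chiral and antichiral rings as subalgebras $A(U)\subset\C[x]$ and $\bar A(U)\subset\C[y]$.

\begin{definition}
A polynomial subalgebra $U\subset\calF^\Gamma$ is \emph{$\Gamma$-full} if $A=A(U)$ and $\bar A=\bar A(U)$ satisfy
\begin{equation}\label{eq:full}
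\C[x]\text{ is finite over }A,\qquad\Frac A=K^\Gamma,\qquad\C[y]\text{ is finite over }\bar A.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:poly}
Let $w_1,\dots,w_k\in\calF$ have symbols in $\C[y]$ generating a subalgebra over which $\C[y]$ is finite. If each $w_{j(0)}$ acts nilpotently on $0\ne v\in\calF$, then $\sigma(v)$ has polynomial coefficients.
\end{lemma}

\begin{proof}
Suppose that $\sigma(v)$ has a pole of order $n>0$ along the prime divisor $t=0$. By finiteness there is $w=w_j$ such that $\sum\partial_it\cdot\partial\sigma(w)/\partial y_i$ is non-zero modulo $t$. The operator $w_{(0)}$ induces a derivation of $\gr\calF$ that commutes with $\partial$, sends $x^i$ to $\partial\sigma(w)/\partial y_i$ and kills $y,\psi,\chi$. It sends $\sigma(v)$ to an element with a pole of order exactly $n+1$. So no power of $w_{(0)}$ kills $v$.
\end{proof}

For $w$ in the antichiral ring of $V$, the operator $w_{(0)}$ lowers $\bD$. Hence:

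\begin{corollary}\label{cor:full}
In Theorem~\ref{thm:free}, the subalgebra $V\subset\calF^\Gamma$ is $\Gamma$-full.
\end{corollary}

\subsection{Simplicity and Maximality}

We prove the converse after two lemmata.

\begin{lemma}\label{lem:span}
Let $A\subset\C[x]^\Gamma$ and $\bar A\subset\C[y]^\Gamma$ be graded subalgebras satisfying \eqref{eq:full}.
\begin{enumerate}
\item The linear forms among the iterated partial derivatives of homogeneous elements of $\bar A$ span all linear forms.
\item Any Poisson subalgebra $E\subset\C[x,y]^\Gamma$ containing $A$ and $\bar A$ satisfies $K\cdot E=K[y]$ and $K^\Gamma\cdot E=K[y]^\Gamma$. It is finitely generated, with normalisation $\C[x,y]^\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A common zero of the linear forms in (1) is a zero of all elements of $\bar A$ of positive degree, hence is the origin. In (2), the algebra $K\cdot E$ is stable under the $K$-linear operators $\{f,\cdot\}$, $f\in A$, and so under all $\partial/\partial y_i$. Now use (1) and average over $\Gamma$. The last claim follows since $\C[x,y]$ is finite over $A\otimes\bar A$.
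\end{proof}

For $v\in\calF^{[k]}$, let $o(v)$ be the restriction of $v_{(k-1)}$ to $K$, and extend $o$ linearly. The operator $o(v)$ is a differential operator of order at most $k$, whose symbol of order $k$ is the Higgs symbol of $v$. As in \cite{Zhu96}, the commutator formula reads
\begin{equation}\label{eq:zhu}
[o(a),o(b)]=o\bigl(\Res_z(1+z)^{\Delta(a)-1}a(z)b\bigr).
\end{equation}

\begin{lemma}\label{lem:zero}
Let $w$ be a homogeneous element of the antichiral ring of a polynomial subalgebra, with symbol $f(y)$. Then $o(w)=f(\partial_1+u_1,\dots,\partial_r+u_r)$.
\end{lemma}

\begin{proof}
The operator $D=G_{(0)}+G_{(1)}$ kills $w$, by parity and as $\bD\ge0$. Put $X_i=\Res_z\log(1+z)\chi_i(z)$. Then $[X_i,\psi^j(z)]=\delta_i^j/(1+z)$, and hence
\[
[X_i,D]=\Res_z\bigl(y_i(z)+(1+z)^{-1}u_i(z)\bigr).
\]
By \eqref{eq:zhu},
\[
[\partial_i+u_i,o(w)]=o(DX_iw)=[o(G),o(X_iw)].
\]
This is zero, because $o(G)$ is odd and $K$ is even. Since $du=0$, the substitution $\partial_i\mapsto\partial_i+u_i$ is an automorphism of the ring of differential operators on $K$. So $o(w)$ is a polynomial in the $\partial_i+u_i$ with constant coefficients. This polynomial is homogeneous of degree $\deg f$ by the $m$-grading, and its symbol is $f$.
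\end{proof}

\begin{proposition}\label{prop:full}
Let $U$ be $\Gamma$-full.
\begin{enumerate}
\item $u=d\log\delta$ for a homogeneous $\Gamma$-semi-invariant polynomial $\delta$, and $A(U)=\C[x]^\Gamma$.
\item $U_K=\calF$, the algebra $U$ is of Higgs type with normalised Higgs branch $\calM_\Gamma$, and $\bar A(U)=\C[y]^\Gamma$.
\item No other polynomial subalgebra of $\calF^\Gamma$ contains $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $A=A(U)$ and $\bar A=\bar A(U)$.

(1) Let $\delta\ne0$ be a local holomorphic solution of $d\delta=\delta u$. If $w\in\bar A$ has positive degree and symbol $f$, then $o(w)1\in A$ has negative weight and vanishes. By Lemma~\ref{lem:zero}, $f(\partial_1,\dots,\partial_r)\delta=0$. These $f$ generate a graded ideal of finite codimension, so $\delta$ is a polynomial. It is homogeneous and transforms by a character $\varepsilon$ of $\Gamma$, by our assumptions on $u$.

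Let $\mathbb{D}$ be the Weyl algebra of $\frh$, and let $\calE\subset\mathbb{D}^\Gamma$ be generated by $A$ and the above constant coefficient operators. Then $\calE$ preserves $\delta A$. Following \cite{LS95}, we show that $\calE=\mathbb{D}^\Gamma$. Apply Lemma~\ref{lem:span} to the algebra of principal symbols of $\calE$. It shows that $\mathbb{D}^\Gamma$ is finitely generated as a left and as a right $\calE$-module. By induction on the order, it also shows that each $b\in\mathbb{D}^\Gamma$ has $ab,ba'\in\calE$ for some non-zero $a,a'\in A$. Treating finitely many generators at once, we find such $a,a'$ with $a\mathbb{D}^\Gamma\subset\calE$ and $\mathbb{D}^\Gamma a'\subset\calE$. So $\calE$ contains the ideal $\mathbb{D}^\Gamma a'a\mathbb{D}^\Gamma$. The ring $\mathbb{D}^\Gamma$ is simple \cite{Mon80}, and the claim follows.

The space of $\varepsilon$-semi-invariants in $\C[x]$ is a simple $\mathbb{D}^\Gamma$-module, as one sees by averaging operators over $\Gamma$. Thus it equals $\delta A$. It follows that $A=\C[x]^\Gamma$ and that $A$ is irreducible under the operators $o(v)$, $v\in U$.

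(2) The map $U_K\to\calF$ is injective, because $K\otimes_{K^\Gamma}(\gr\calF)^\Gamma=\gr\calF$. By Lemma~\ref{lem:span}, its image contains even elements $v_i$ of degree one with Higgs symbol $y_i$. So it contains
\begin{equation}\label{eq:recover}
\psi^i=G_{(0)}x^i,\qquad\chi_i=-Q_{(0)}v_i,\qquad y_i=\chi_{i(1)}G+\partial u_i,
\end{equation}
and $U_K=\calF$. A non-zero ideal $N\subset U$ has $N_K=\calF$. Hence $N$ meets $A$, and it contains $\one$ by the irreducibility just shown. So $U$ is simple.

The filtration of $\calF$ induces an $R$-filtration on $U$. Lemma~\ref{lem:span} gives (H1). Condition (H2) holds since $M\subset\C[x,y]\otimes\langle\psi^i,\chi_i\rangle$. Finally, $U$ with the opposite $\calN=2$ structure is also of Higgs type. Applying Corollary~\ref{cor:full} and (1) to it gives $\bar A=\C[y]^\Gamma$.

(3) Let $U\subset U'\subset\calF^\Gamma$ with $U'$ polynomial. The algebra $U'$ has no odd elements of weight $0$ or $\frac12$, so $T_{(2)}U'_1=0$ by \eqref{eq:modes}. Hence $U'$ has an invariant bilinear form with $(\one,\one)=1$; see \cite{Li94} and, for superalgebras, \cite[Section~2.1]{BG25}. Its restriction to the simple algebra $U$ is non-degenerate. So $U'=U\oplus U^\perp$ as $U$-modules. For $v\in U^\perp$, Lemma~\ref{lem:loc}~(3) gives $0\ne f\in A$ and $n$ with $f_{(-1)}^nv\in U\cap U^\perp=0$. As $f_{(-1)}$ is invertible on $\calF$, we get $v=0$.
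\end{proof}

\subsection{The Reflection Group}

The negative modes of $G$ restrict the zeros of $\delta$.

\begin{proposition}\label{prop:refl}
Suppose that a $\Gamma$-full subalgebra $U$ exists. Then there is a unique normal reflection subgroup $\Gamma_0\subset\Gamma$ such that $\delta$ vanishes to order $|\Gamma_{0,Z}|-1$ along every prime divisor $Z$. In particular, $c=c_{\Gamma_0}$.
\end{proposition}

\begin{proof}
Let $\Lambda_N=\prod_{n=1}^N\prod_{i=1}^r\psi^i_{(-n)}\one$. For a rational differential form $\omega$ on $\frh$, let $[\omega]_N\in\calF$ be obtained by replacing $dx^i$ by $\psi^i_{(-N-1)}$ and applying the result to $\Lambda_N$. These vectors are killed by $y_{i(n)}$ for $n\ge1$, by $x^i_{(n)}$ for $n\ge0$ and by $\psi^i_{(n)}$ for $n\ge-N$. Therefore
\begin{equation}\label{eq:deRham}
G_{(-N)}[\omega]_N=[d\omega-Nu\wedge\omega]_N,\qquad(G_{(0)}f)_{(-N-1)}[\omega]_N=[df\wedge\omega]_N
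\end{equation}
for $f\in K$. Also $[g\,dx^1\wedge\dots\wedge dx^r]_N=\pm[g]_{N+1}$.

Fix $Z$, let $e=|\Gamma_Z|$ and let $k$ be the order of $\delta$ along $Z$. Choose $f_2,\dots,f_r\in\C[x]^\Gamma$ that are algebraically independent on $Z$, and $g_0\in\C[x]^\Gamma$ of order $e$ along $Z$. Define $g_N\in K$ recursively by
\[
g_{N+1}\,dx^1\wedge\dots\wedge dx^r=(dg_N-Ng_Nu)\wedge df_2\wedge\dots\wedge df_r.
\]
By \eqref{eq:deRham}, $[g_N]_N\in U$, so all $g_N$ are polynomials. If $g_N$ has order $e-N$ along $Z$ and $e-N\ne Nk$, then $g_{N+1}$ has order $e-N-1$. This cannot go on indefinitely. Hence $e=N(k+1)$ for some $N$, that is, $p_Z=k+1$ divides $|\Gamma_Z|$.

Let $\Gamma_0$ be generated by the subgroups of order $p_Z$ of the $\Gamma_Z$. It is normal, since $\delta$ is semi-invariant. For a mirror $Z$ of $\Gamma$, multiply linear equations of the hyperplanes in the $\Gamma_0$-orbit of $Z$. The product transforms by a character of $\Gamma_0$ that is faithful on $\Gamma_{0,Z}$ and trivial on reflections with mirror outside the orbit. Evaluating on the generators, we see that its image has order $p_Z$. Thus $|\Gamma_{0,Z}|=p_Z$. Finally, $\kappa=\deg\delta$ is the number of reflections in $\Gamma_0$, which is $\sum(p_i-1)$. Lemma~\ref{lem:N2} gives \eqref{eq:ST}.
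\end{proof}

\section{Uniqueness and Orbifolds}\label{sec:unique}

In this section, we show that $(\Gamma_0,\Gamma)$ determines the algebra and that one can pass from $\Gamma$ to $\Gamma_0$. Both statements are proved in rank one and then transported along the mirrors.

\subsection{Rank One}

Let $r=1$, $\Gamma=\Z_e$ and $\delta=x^{p-1}$ with $p\mid e$. The fermion number, which counts $\psi$ minus $\chi$, is a grading of $\calF$. The elements $J,L,G,Q$ have fermion numbers $0,0,1,-1$.

\begin{lemma}\label{lem:primary}
Let $0\ne v\in\calF$ be killed by $J_{(n)}$, $L_{(n+1)}$ and $G_{(n)}$ for all $n\ge1$.
\begin{enumerate}
\item If $Q_{(n)}v=0$ for all $n\ge1$, then $v$ has non-zero Higgs symbol.
\item If $v$ has fermion number zero, then $Q_{(n)}v=0$ for all $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\gr\calF$ is freely generated over $K[y]$ by $x_n=x_{(-n-1)}$, $y_n=y_{(-n-1)}$, $\psi_n=\psi_{(-n)}$ and $\chi_n=\chi_{(-n)}$, $n\ge1$. Let $\mathfrak n$ be the ideal generated by these variables. Modulo derivations with values in $\mathfrak n$, the four families of modes induce
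\[
x\frac{\partial}{\partial x_n}-y\frac{\partial}{\partial y_n},\qquad(n+1)y\frac{\partial}{\partial y_n},\qquad-ny\frac{\partial}{\partial\chi_n},\qquad nx\frac{\partial}{\partial\psi_n}.
\]
So the part of $\sigma(v)$ of lowest $\mathfrak n$-adic order involves none of $x_n,y_n,\chi_n$. In particular, $v$ cannot have negative fermion number. In case (1) that part does not involve the $\psi_n$ either, so it lies in $K[y]$.

In case (2), suppose that $l\ge1$ is maximal with $Q_{(l)}v\ne0$. By the $\calN=2$ relations, $Q_{(l)}v$ again satisfies the hypothesis of the lemma. It has fermion number $-1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:rank1}
There is at most one $\Z_e$-full subalgebra $U\subset\calF$. If it exists, then $U$ and $x^p$ generate a $\Z_p$-full subalgebra $U^+$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:full}~(2), $U$ has an antichiral element $w$ with symbol $y^e$. The subalgebra generated by $x^e,w,Q,G$ is $\Z_e$-full, so it equals $U$ by Proposition~\ref{prop:full}~(3). By parity and as $\bD\ge0$ on $U$, the element $w$ is killed by $G_{(0)}$ and by all modes in Lemma~\ref{lem:primary}. Part (1) of that lemma shows that $w$ is determined in $\calF$ by its symbol. Applied to the components of $w$, it also shows that $w$ has fermion number zero. This proves uniqueness.

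The elements on which the derivation $w_{(0)}$ acts nilpotently form a subalgebra containing $U$. By Lemma~\ref{lem:poly}, it suffices to show that it contains $x^p$. Suppose that the span $N$ of the vectors
\[
w_{(n_1)}\cdots w_{(n_{p+1})}x^p,\qquad n_i\ge0,
\]
is non-zero. It has $\bD<0$ and is stable under $J_{(n)}$ and $L_{(n+1)}$, $n\ge1$. The vector $x^p$ is killed by $G_{(n)}$, $n\ge1$, and by $G_{(-1)}G_{(0)}$, the latter by \eqref{eq:deRham}. As $w$ commutes with $G$, these operators kill $N$.

Let $v\in N$ be non-zero and homogeneous of minimal degree, with $(\Delta,\bD)=(b,a)$. By Lemma~\ref{lem:primary}~(2), all four families of modes kill $v$. Using $[Q_{(2)},G_{(-1)}]=L_{(1)}+2J_{(0)}+c/3$ and $c/3=1-2p$, we find
\[
0=Q_{(1)}Q_{(2)}G_{(-1)}G_{(0)}v=(2a-b-2p)\,Q_{(1)}G_{(0)}v=(2a-b-2p)\,a\,v.
\]
This contradicts $a<0\le b$.
\end{proof}

\subsection{Localisation along a Divisor}

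Let $r$ be arbitrary and $V\subset\calF$ be $\Gamma$-full. For a prime divisor $Z$, the ring $B_Z=\calO_Z^{\Gamma_Z}$ is a localisation of an \'etale $\C[x]^\Gamma$-algebra. Let $V_Z\subset\calF$ be generated by $V$ and $B_Z$.

If $Z$ is a mirror, choose coordinates such that $Z=\{x^1=0\}$ and $\Gamma_Z$ fixes $x'=(x^2,\dots,x^r)$. Put $e=|\Gamma_Z|$ and $p=|\Gamma_{0,Z}|$. Let $\calF'$ be generated by the free fields with index at least $2$, and $\calF^1$ by $(x^1)^{\pm1},y_1,\psi^1,\chi_1$. Let $Q^1,G^1\in\calF^1$ be the rank one supercurrents for $(x^1)^{p-1}$.

\begin{lemma}\label{lem:slice}
\begin{enumerate}
\item The symbols of $V_Z$ are regular along $Z$, and $V$ is spanned by the homogeneous elements of $\calF^\Gamma\cap\bigcap_ZV_Z$.
\item If $\Gamma_Z$ is trivial, then $V_Z$ is generated by $\calO_Z$ and $\calF_0$.
\item If $Z$ is a mirror, then $U=V_Z\cap\calF^1$ is $\Z_e$-full with respect to $Q^1,G^1$, and $V_Z$ is generated by $B_Z$, $\calF'$ and $U$.
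\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $B_Z$ is flat and $\gr V$ is torsion-free over $A=\C[x]^\Gamma$, the space $B_Z\otimes_A\gr V$ embeds into $\gr\calF$. So it equals $\gr V_Z$ by Lemma~\ref{lem:loc}. The span in question is thus a polynomial subalgebra containing $V$, and Proposition~\ref{prop:full}~(3) applies.

(2) Here $x^i,u_i\in V_Z$. The Higgs symbols of $V_Z$ are stable under all $\partial/\partial y_i$, so they include the $y_i$ by Lemma~\ref{lem:span}~(1). By \eqref{eq:recover}, $\calF_0\subset V_Z$. The subalgebra generated by $\calO_Z$ and $\calF_0$ already has all symbols that are regular along $Z$, so it is $V_Z$.

(3) The Higgs symbols of $V_Z$ are stable under $\partial/\partial y_j$ for $j\ge2$. The linear forms obtained from $\bar A(V)$ by these derivatives are $\Gamma_Z$-invariant. So they agree with those obtained from the restrictions to $y_1=0$, and as in Lemma~\ref{lem:span}~(1) they span $y_2,\dots,y_r$. Write $\delta=(x^1)^{p-1}\delta'$ with $\delta'\in B_Z^\times$. Then $u_j\in B_Z$ for $j\ge2$, and \eqref{eq:recover} gives $\calF'\subset V_Z$. Moreover $V_Z$ contains
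\[
Q^1=Q-\sum_{j\ge2}x^j\chi_j,\qquad G^1=G-\sum_{j\ge2}y_j\psi^j+\partial\bigl(\delta'^{-1}G_{(0)}\delta'\bigr).
\]

Let $V^-\subset V_Z$ be generated by $B_Z,\calF',Q^1,G^1$. Together with $K$ it generates $\calF$. By Lemma~\ref{lem:loc}~(3), each element of $\calF^{\Gamma_Z}$ is sent into $V^-$ by a power of $t=((x^1)^e)_{(-1)}$. The $\Gamma_Z$-invariant elements of a fixed degree with coefficients in $\calO_Z$ form a finitely generated module over the operators $g_{(-1)}$, $g\in B_Z$. So one power of $t$ works for all of them. On this module $t$ differs from $(x^1_{(-1)})^e$ by a commuting nilpotent operator. We conclude:
\begin{itemize}
\item[$(*)$] In each degree, $V^-$ contains all $\Gamma_Z$-invariant elements whose coefficients vanish to sufficiently high order along $Z$.
\end{itemize}

The modes of the generators of $\calF'$ that change the degree generate a Weyl-Clifford algebra acting on $V_Z$. Hence, if we expand an element of $V_Z$ in the creation operators of this algebra, each component $v$ lies in $V_Z$. Expand the coefficients of $v$ in Laurent series in $x^1$ over $\C(x')$. By $(*)$, $v$ is the sum of an element of $V^-$ and a truncation that lies in
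\[
N=V_Z\cap(\C(x')\otimes\calF^1).
\]
This is a $\C(x')$-subspace stable under $\partial_j=y_{j(0)}$, $j\ge2$. Such a subspace is spanned by constant vectors, as one sees by differentiating reduced echelon bases. So $N=\C(x')\otimes U$, which proves the claim on generators.

The algebra $U$ is $\Z_e$-invariant and contains $Q^1,G^1,(x^1)^e$. It is graded by its own $\calN=2$ structure, and it is polynomial by (1). Choose a homogeneous element of $\bar A(V)$ whose symbol contains a monomial $y_1^k$, $k>0$, and decompose it as above. This shows that the monomial $y_1^k$ occurs in some homogeneous element of $U$. That element has $\bD=0$, so $\bar A(U)\ne\C$ and $U$ is full.
\end{proof}

\begin{theorem}\label{thm:N2}
For each pair $(\Gamma_0,\Gamma)$ as in Proposition~\ref{prop:refl} there is at most one $\Gamma$-full subalgebra $V\subset\calF$. It exists if and only if there is a $\Gamma_0$-full subalgebra $\W_{\Gamma_0}$ for the same $\delta$, and then $V=\W_{\Gamma_0}^\Gamma$.

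Up to isomorphism, these are exactly the $\calN=2$ vertex operator superalgebras of Higgs type. Two of them are isomorphic if and only if their pairs are conjugate.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:slice} and Proposition~\ref{prop:rank1}, the pair determines every $V_Z$ and hence $V$.

Given $V$, let $\W\subset\calF^{\Gamma_0}$ be generated by $V$ and $\C[x]^{\Gamma_0}$. If $\Gamma_Z$ is trivial, then $\W\subset V_Z$. If $Z$ is a mirror, then by Lemma~\ref{lem:slice}~(3), $\W$ lies in the algebra generated by $\calO_Z^{\Gamma_{0,Z}}$ and $U^+\otimes\calF'$. Now $U^+\otimes\calF'$ is $\Gamma_{0,Z}$-full for the polynomial $(x^1)^{p-1}$, so Lemma~\ref{lem:slice}~(1) applies to it. In both cases the symbols of $\W$ are regular along $Z$. Thus $\W$ is $\Gamma_0$-full, and $\W^\Gamma=V$ by Proposition~\ref{prop:full}~(3). Conversely, if $\W_{\Gamma_0}$ exists, it is $\Gamma$-stable by uniqueness and its invariants are $\Gamma$-full.

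The remaining claims follow from Theorem~\ref{thm:free}, Corollary~\ref{cor:full} and Propositions~\ref{prop:full} and~\ref{prop:refl}.
\end{proof}

A tensor product of full subalgebras is full for the product group. Uniqueness therefore gives $\W_{\Gamma_0\times\Gamma_0'}=\W_{\Gamma_0}\otimes\W_{\Gamma_0'}$ whenever the two factors exist.

\section{Small $\calN=4$ Symmetry}\label{sec:N4}

In this section, we construct $\W_{\Gamma_0}$ for every real reflection group and prove the Main Theorem. Let $\Gamma_0\subset O(r)$ be such a group and $\delta$ the product of its positive roots. We use orthonormal coordinates. The polynomial $\delta$ is harmonic, because $\sum\partial_i^2\delta$ is anti-invariant of degree smaller than $\deg\delta$.

\begin{lemma}\label{lem:N4}
The fields \eqref{eq:N4} generate a quotient of the small $\calN=4$ algebra. Here $J^+=\frac12x\cdot x$, and $J^-$ has symbol $\frac12y\cdot y$.
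\end{lemma}

\begin{proof}
The group $\SL_2$ acts on $\calF$, fixing $x,y,J,L$, with $(\chi,\psi)$ as a doublet. Then $(G^\pm,\tG^\pm)$ are doublets. Lemma~\ref{lem:N2} gives the $\calN=2$ relations for $G^+,\tG^-$. Wick's formula gives $G^+(z)G^-(w)\sim0$, as $\chi\cdot\chi=0$, and it gives \eqref{eq:GG} for $a=b=+$. Applying $\SL_2$, we obtain all products of two supercurrents except the $a_n=G^-_{(n)}\tG^-$.

Every linear combination of $G^-$ and $\tG^-$ commutes with itself, so $\tG^-_{(n)}G^-=-a_n$. By degree, $a_n=0$ for $n\ge4$, and Wick's formula gives
\[
a_3=-6\sum_i(\partial_iu_i+u_i^2)=-6\,\delta^{-1}\sum_i\partial_i^2\delta=0.
\]
Skew-symmetry now yields $a_2=0$ and $a_0=\frac12\partial a_1$. This is \eqref{eq:GG} with $J^-=\frac12a_1$, whose symbol is as stated.

The products of $J^0$ and $T$ with the supercurrents are known from the $\calN=2$ relations and $\SL_2$. For $J^\pm$ we use
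\[
2G^a_{(n)}J^\pm=-G^\pm_{(1)}G^a_{(n)}\tG^\pm,\qquad n\ge0.
\]
For $a=\mp$ the right-hand side is already known. For $a=\pm$ it vanishes if $n\ge1$, and for $n=0$ it equals $-G^\pm_{(0)}J^\pm$, which is therefore zero. The products with $\tG^a$ follow by $\SL_2$, and those between even generators follow from the commutator formula. All these deductions are valid in the universal small $\calN=4$ algebra too, so they give its relations.
\end{proof}

\begin{proposition}\label{prop:exist}
The subalgebra $\W_{\Gamma_0}\subset\calF$ generated by $\C[x]^{\Gamma_0}$ and the fields \eqref{eq:N4} is $\Gamma_0$-full.
\end{proposition}

\begin{proof}
First let $r=1$ and $\Gamma_0=\Z_2$. Then $\W_{\Z_2}$ is generated by the supercurrents, so $J^-_{(0)}$ is locally nilpotent on it. By Lemma~\ref{lem:poly} it is full.

In general, the generators have regular coefficients along every prime divisor other than the mirrors, and so do all elements of $\W_{\Gamma_0}$. Let $Z=\{x^1=0\}$ be a mirror and write $\delta=x^1\delta'$. Consider the algebra generated by $B_Z$ and $\W_{\Z_2}\otimes\calF'$. Its symbols are regular along $Z$ by Lemma~\ref{lem:slice}~(1). It contains $\C[x]^{\Gamma_0}$, $G^+$ and $\tG^+$. If $G^-_Z$ denotes the supercurrent of $\W_{\Z_2}\otimes\calF'$, then it also contains
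\[
G^-=G^-_Z-\partial\bigl(\delta'^{-1}(G^-_Z)_{(0)}\delta'\bigr),
\]
and similarly $\tG^-$. Hence $\W_{\Gamma_0}$ is polynomial. For $f\in\C[x]^{\Gamma_0}$ homogeneous of degree $k$, the element $(J^-_{(0)})^kf$ has $\bD=0$ and symbol $k!\,f(y)$. So \eqref{eq:full} holds.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For a pair $(\Gamma_0,\Gamma)$ in $O(r)$, the algebra $\W_{\Gamma_0}^\Gamma$ contains the fields \eqref{eq:N4}. It is of Higgs type, with the stated Higgs branch and central charge, by Proposition~\ref{prop:exist}, Theorem~\ref{thm:N2} and Section~\ref{sec:full}.

Conversely, let $V$ be a small $\calN=4$ algebra of Higgs type, embedded into $\calF^\Gamma$ by Theorem~\ref{thm:free}. The symbols of $J^+$ and $J^-$ are $\Gamma$-invariant quadratic forms in $x$ and $y$, and their bracket is $-\sum x^iy_i$. So they are non-degenerate and dual to each other. A finite subgroup of $O(r,\C)$ is conjugate to a subgroup of $O(r)$. We may thus assume that the symbols are $\frac12x\cdot x$ and $\frac12y\cdot y$ and that $\Gamma\subset O(r)$. Then $\Gamma_0$ is real, and $V=\W_{\Gamma_0}^\Gamma$ by Theorem~\ref{thm:N2}. Chiral and antichiral elements are determined by their symbols, so the $J^\pm$ of $V$ are those of Lemma~\ref{lem:N4}. Together with the $\calN=2$ structure they determine the $\calN=4$ structure.

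Finally, isomorphic algebras have pairs that are conjugate in $\GL_r(\C)$. Orthogonal representations of a finite group that are isomorphic over $\C$ are isometric, so the pairs are conjugate in $O(r)$.
\end{proof}

For example, $r=1$ gives exactly three algebras: $\beta\gamma\otimes\SF$, its $\Z_2$-orbifold and the simple small $\calN=4$ algebra of central charge $-9$ studied in \cite{Ada16}. In general, $-c/3$ is a non-negative integer, and up to finite orbifolds there are only finitely many algebras for each value of $c$.

\section{Yang-Mills Theory}\label{sec:SYM}

In this section, we locate the Yang-Mills algebras in the classification. Let $\frg$ be a simple Lie algebra with adjoint group $G_{\mathrm{ad}}$, Cartan subalgebra $\frh$ and Weyl group $W$. By definition \cite{BLL15}, $\mathbb{V}(\SYM_\frg)$ is the cohomology of the relative BRST differential $d$ on
\[
C=\bigl((\beta\gamma\otimes\SF)^{\otimes\dim\frg}\bigr)^{G_{\mathrm{ad}}},
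\]
where all four generating fields are $\frg$-valued. Denote the two bosonic ones by $X$ and $Y$. We use three known results.
\begin{enumerate}
\item $\mathbb{V}(\SYM_\frg)$ has a small $\calN=4$ structure with $c=-3\dim\frg$, whose supercurrents are the invariant products of one boson and one fermion \cite{BLL15}.
\item It is graded unitary, and in particular simple \cite{BG25}.
\item Restriction identifies the invariant functions on the commuting scheme of $\frg$ with $\C[\frh\oplus\frh]^W$ \cite{LNY24}.
\end{enumerate}

\begin{corollary}\label{cor:SYM}
$\mathbb{V}(\SYM_\frg)$ is of Higgs type and isomorphic to $\W_W$.
\end{corollary}

\begin{proof}
Filter $C$ like $\calF$, and filter the cohomology by the images of the cocycles in $F^sC$. Conditions (R1)--(R3) are inherited from $C$. The differential is cubic in the modes and maps $F^s$ to $F^{s-1/2}$. Let $E^s$ be the cohomology at $\gr^sC$ of the induced derivation.

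We have $\gr^0C=\C[\frg\oplus\frg]^{G_{\mathrm{ad}}}$, and the image of $\gr^{1/2}C$ in it is the invariant part of the ideal of $[X,Y]=0$. Thus $E^0=\C[\frh\oplus\frh]^W$ by (3). As $\gr^{1/2}C$ is a module of covariants, $E^{1/2}$ is finitely generated over $E^0$. A cocycle with zero class in $E^0$ is cohomologous to one in $F^{1/2}C$. So $H$ is a Poisson subalgebra of $E^0$. Similarly, $M$ is a subquotient of $E^{1/2}$.

Invariant polynomials in $X$ alone or in $Y$ alone are cocycles. By Lemma~\ref{lem:span}, $H$ is finitely generated with normalisation $E^0$, and (H1) and (H2) follow. With (1) and (2), the Main Theorem applies, and $\Gamma=W$. The central charge shows that $\Gamma_0$ has $(\dim\frg-r)/2$ reflections. Hence $\Gamma_0=W$.
\end{proof}

\end{document}
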